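\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\BB}{\mathbb B}
\allowdisplaybreaks

\begin{document}

\title{On the classification of compact splitting complex submanifolds of quotients of \\ bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X=\Omega/\Gamma$ be the quotient of a bounded symmetric domain by a torsion-free discrete group of automorphisms. We classify the compact complex submanifolds $S\subset X$ whose tangent sequence splits holomorphically, with no assumption on the dimension of $S$ or on its tangent spaces. The sequence splits if and only if $S$ lifts to the graph of an equivariant holomorphic map $\varphi:\Omega_1\to\Omega_2$ in a totally geodesic product $\Omega_1\times\Omega_2\subset\Omega$. In particular $S$ is Hermitian locally symmetric. One may take $\varphi$ to depend only on the rank-1 factors of $\Omega_1$. The proof rests on a Schwarz lemma for the adjoint action of the differential of a holomorphic map into $X$, from which we deduce that every holomorphic bundle map $T(X)|_S\to T(S)$ is parallel. As applications we prove the two conjectures of Mok and Ng, on type-I domains of rank 2 and on type-IV domains, and we give for each irreducible $\Omega$ a dimension above which splitting forces total geodesy. This bound is shown to be optimal for all classical domains other than $D^I_{2,p}$, $p\ge5$, for which optimality is equivalent to an existence problem on compact ball quotients.
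\end{abstract}

\section{Introduction}

A complex submanifold $S$ of a complex manifold $X$ is called splitting when $T(S)$ has a holomorphic complement in $T(X)|_S$. Totally geodesic complex submanifolds of K\"ahler manifolds have this property, and one asks how far the converse holds when $S$ is compact. Van de Ven~\cite{VdV} showed that in $\mathbb P^n$ only the linear subspaces are splitting. Hyperquadrics were treated by Jahnke~\cite{Ja}, and other rational homogeneous spaces by Ding~\cite{Di}. On the noncompact side Mok~\cite{Mo05} proved that compact splitting submanifolds of ball quotients are totally geodesic. In this article $X=\Omega/\Gamma$ is a quotient of an arbitrary bounded symmetric domain.

In rank $\ge2$ the converse fails, because the graph of any holomorphic map is splitting in the product of its source and target. Mok and Ng~\cite{MN} proved total geodesy for irreducible $\Omega$ under either of two further hypotheses, viz., that all tangent vectors to $S$ are characteristic, or that $\dim(S)$ is large. Their condition on the dimension reads $\dim(S)>p$ for $\Omega=D^I_{2,p}$ and $\dim(S)>n/\sqrt2$ for $\Omega=D^{IV}_n$. They conjectured that $\dim(S)\ge p$, resp.\ $\dim(S)\ge2$, is enough, and they obtained a partial result for surfaces in quotients of $D^I_{2,2}\cong D^{IV}_4$. For curves in the moduli space $\mathcal A_g$ of abelian varieties there is a complete answer due to M\"oller and Viehweg~\cite{MV}, who also allow cusps. The splitting curves are the Kobayashi geodesics, and they lift to graphs over totally geodesic disks. In higher dimensions total geodesy has also been deduced from hypotheses of other kinds, such as Arakelov equalities in $\mathcal A_g$ (\cite{MVZ}, \cite{CGT}) or, for immersions between ball quotients, a decomposition of the normal bundle into line bundles~\cite{Du}.

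We show that, in every dimension and for every $\Omega$, graphs account for all compact splitting submanifolds. More precisely, $S$ lifts to the graph of an equivariant holomorphic map in a totally geodesic product $\Omega_1\times\Omega_2\subset\Omega$, and only the rank-1 factors of $\Omega_1$ can contribute to a failure of total geodesy. Both conjectures of Mok and Ng follow at once.

We take from~\cite{MN} the idea of using the K\"ahler-Einstein metric of $S$. In that article the splitting is used to manufacture tensors on $S$, which are parallel by a theorem of Bochner. Here we prove that the splitting itself is parallel. Bochner's theorem does not apply to it, since $T(X)|_S$ need not be Hermitian-Einstein. Instead we contract the splitting with the differential of the inclusion by means of the Lie bracket, and we estimate the result from below by an integral formula and from above by a Schwarz lemma. The two estimates turn out to match exactly.

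The results are stated in \S2. In \S3 we prove the Schwarz lemma, in \S4 the parallelism of splittings, and in \S5 the classification. In \S6 we derive the dimension bounds for irreducible domains and examine their sharpness.

\section{Background and statements of results}

\subsection{Structure of compact splitting submanifolds}

Throughout, $\Omega$ is a bounded symmetric domain with the K\"ahler-Einstein metric defined by the Killing form, $\Gamma\subset\Aut(\Omega)$ is a torsion-free discrete subgroup, and $X=\Omega/\Gamma$. Neither irreducibility of $\Omega$ nor finiteness of the volume of $X$ is assumed. By $S$ we denote a compact connected complex manifold of dimension $s\ge1$. A holomorphic map $f:S\to X$ lifts to a map $F:\widetilde S\to\Omega$ on the universal cover, equivariant under a homomorphism $\tau:\pi_1(S)\to\Gamma$.

\begin{defi}[{\bf splitting immersion}]
A holomorphic immersion $f:S\to X$ is splitting if there is a holomorphic bundle map $\pi:f^*T(X)\to T(S)$ with $\pi\circ df=\mathrm{id}$. A submanifold is splitting if its inclusion is.
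\end{defi}

\begin{defi}[{\bf totally geodesic product}]
A totally geodesic product in $\Omega$ is a complete totally geodesic complex submanifold of $\Omega$ together with a decomposition of it as a product $\Omega_1\times\Omega_2$ of K\"ahler manifolds. The factors are bounded symmetric domains, and we allow $\Omega_2$ to be a point.
\end{defi}

Our main result is the following.

\begin{theorem}\label{main}
Let $f:S\to X=\Omega/\Gamma$ be a holomorphic immersion of a compact connected complex manifold. The following are equivalent.
\begin{enumerate}
\item[{\rm(a)}] $f$ is splitting.
\item[{\rm(b)}] There is a totally geodesic product $\Omega_1\times\Omega_2\subset\Omega$, on which $\tau(\pi_1(S))$ acts through $\Aut(\Omega_1)\times\Aut(\Omega_2)$, such that $F$ maps $\widetilde S$ biholomorphically onto the graph of a holomorphic map $\varphi:\Omega_1\to\Omega_2$.
\end{enumerate}
When these hold, $S$ is Hermitian locally symmetric and uniformized by $\Omega_1$, and every holomorphic complement of $T(S)$ in $f^*T(X)$ is a parallel subbundle. Furthermore, the product can be chosen so that
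\begin{enumerate}
\item[{\rm(1)}] $f$ is totally geodesic if and only if $\varphi$ is constant;
\item[{\rm(2)}] $\varphi$ is constant along each irreducible factor of $\Omega_1$ of rank $\ge2$.
\end{enumerate}
\end{theorem}

Conversely, every graph which is equivariant under a cocompact lattice of $\Aut(\Omega_1)$ occurs for some $\Gamma$ (Proposition~\ref{real}).

If $f$ is an immersion, the induced metric on $S$ has negative Ricci curvature by the Gauss equation. By Aubin~\cite{Au} and Yau~\cite{Ya1}, $S$ then carries a K\"ahler-Einstein metric of Ricci curvature $-1$ (cf.\ \cite[Proposition 2.1]{MN}). We deduce Theorem~\ref{main} from the next statement, in which $f$ need not be an immersion and $\pi$ need not be a splitting.

\begin{theorem}\label{par}
Let $(S,h)$ be a compact K\"ahler-Einstein manifold of Ricci curvature $-1$ and $f:S\to X$ be a holomorphic map. Then every holomorphic bundle map $\pi:f^*T(X)\to T(S)$ is parallel with respect to the Levi-Civita connections of $X$ and $(S,h)$.
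\end{theorem}

\subsection{Total geodesy under dimension restrictions}

We use the notation of~\cite{MN} for the irreducible domains, and write $\BB^k$ for the unit ball and $\Delta=\BB^1$. In view of the isomorphisms $D^{II}_4\cong D^{IV}_6$ and $D^{III}_2\cong D^{IV}_3$, the following table covers all irreducible domains of rank $\ge2$. Its last column defines an integer $\delta(\Omega)$. The domain $\Omega'$ in the middle column will be used in \S6.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|l}
\Omega&\Omega'&\delta(\Omega)\\ \hline
D^I_{2,p},\ p\ge2&\BB^{p-1}&p-1\\
D^I_{m,n},\ 3\le m\le n&D^I_{m-1,n-1}&(m-2)(n-2)+1\\
D^{II}_n,\ n=5,6&D^{II}_{n-2}&3\\
D^{II}_n,\ n\ge7&D^{II}_{n-2}&\frac12(n-4)(n-5)+1\\
D^{III}_n,\ n\ge3&D^{III}_{n-1}&\frac12(n-1)(n-2)+1\\
D^{IV}_n,\ n\ge3&\Delta&1\\
D^V&\BB^5&5\\
D^{VI}&D^{IV}_{10}&5
\end{array}
\]

\begin{theorem}\label{dim}
Let $\Omega$ be irreducible of rank $\ge2$.
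\begin{enumerate}
\item[{\rm(1)}] Any compact splitting submanifold $S\subset\Omega/\Gamma$ with $\dim(S)>\delta(\Omega)$ is totally geodesic.
\item[{\rm(2)}] Suppose that $\Omega$ is not one of $D^V$, $D^{VI}$, $D^I_{2,p}$ with $p\ge5$. Then the bound is optimal, i.e., for some torsion-free discrete $\Gamma$ there is a compact splitting submanifold of $\Omega/\Gamma$ of dimension $\delta(\Omega)$ which is not totally geodesic.
\item[{\rm(3)}] For $D^I_{2,p}$ with $p\ge3$ the bound is optimal if and only if there is a nonconstant holomorphic map $\BB^{p-1}\to\Delta$ equivariant under a homomorphism from a cocompact lattice of $\Aut(\BB^{p-1})$ to $\Aut(\Delta)$.
\end{enumerate}
\end{theorem}

As special cases of (1) we obtain Conjectures 5.1 and 5.2 of~\cite{MN}.

\begin{cor}
A compact splitting submanifold of dimension $\ge p$ in $D^I_{2,p}/\Gamma$, $p\ge2$, or of dimension $\ge2$ in $D^{IV}_n/\Gamma$, $n\ge3$, is totally geodesic.
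\end{cor}

\section{A Schwarz lemma for the adjoint action on quotients of bounded symmetric domains}

We first fix notation (see~\cite{He}). Let $\fg_{\mathbb R}$ be the Lie algebra of $\Aut(\Omega)$, $\fg$ its complexification and $B$ the Killing form. Each point $o\in\Omega$ gives a decomposition $\fg=\fp^-\oplus\fk\oplus\fp^+$ into the eigenspaces, of eigenvalues $-1,0,1$, of $\ad Z$ for an element $Z\in\fk$. Here $\fp^+=T_o(\Omega)$, and $\fp^+$ and $\fp^-$ are abelian and dual to each other under $B$. Let $x\mapsto x^*$ be the conjugate-linear map equal to the conjugation over $\fg_{\mathbb R}$ on $\fp^\pm$ and to its negative on $\fk$. Then $\langle x,y\rangle:=B(x,y^*)$ is a Hermitian inner product, and
\begin{equation}\label{adj}
[x,y]^*=[y^*,x^*],\qquad\langle[x,y],w\rangle=\langle y,[x^*,w]\rangle.
\end{equation}
We call $c\in\fk$ Hermitian if $c^*=c$. For $u,v,w\in\fp^+$ the Jacobi identity gives
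\begin{equation}\label{trip}
[[u,v^*],w]=[[w,v^*],u],\qquad\langle[[v,v^*],w],w\rangle=|[v^*,w]|^2.
\end{equation}

As $o$ varies, $\fp^\pm$ and $\fk$ define Hermitian holomorphic vector bundles on $X$. We use the same letters for these bundles and for their pull-backs by a holomorphic map $f:S\to X$. The bracket, $B$ and $*$ are parallel for the Hermitian connection $\nabla$, which on $\fp^+$ is the Levi-Civita connection. Write $\theta=df$, a holomorphic section of $T^*(S)\otimes\fp^+$. Over $S$ the curvature of $\nabla$ is
\begin{equation}\label{curv}
R(\xi,\bar\eta)=-\ad[\theta\xi,(\theta\eta)^*].
\end{equation}
The direct sum of the three bundles lifts to the trivial bundle $\widetilde S\times\fg$, whose trivial connection is given by
\begin{equation}\label{flat}
d_\xi=\nabla_\xi+\ad(\theta\xi),\qquad d_{\bar\xi}=\nabla_{\bar\xi}+\ad(\theta\xi)^*.
\end{equation}

From now on until the end of \S5, $(S,h)$ is compact and K\"ahler-Einstein of Ricci curvature $-1$, with curvature tensor $R^S$. Indices refer to a unitary basis $\{e_i\}$ of $T_x(S)$, and we put
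\[
\theta_i=\theta(e_i),\qquad H=\sum_i[\theta_i,\theta_i^*],\qquad|[c,\theta]|^2=\sum_i|[c,\theta_i]|^2.
\]
Pointwise norms are written $|\cdot|$, while $\|\cdot\|$ and $(\cdot,\cdot)$ denote the $L^2$ norm and inner product. A holomorphic section $u$ of any of our bundles satisfies $\nabla_{\bar j}\nabla_iu=-R(e_i,\bar e_j)u$. Put $\square=\frac12\sum_i(\nabla_i\nabla_{\bar i}+\nabla_{\bar i}\nabla_i)$. By \eqref{curv} and the Einstein condition,
\begin{equation}\label{lap}
2\,\square\theta=[H,\theta]-\theta.
\end{equation}

On the real vector space of Hermitian elements of $\fk_x$ define
\[
Lc=\frac12\sum_i\Big(\big[[c,\theta_i],\theta_i^*\big]+\big[\theta_i,[c,\theta_i]^*\big]\Big).
\]
By \eqref{adj}, $Lc$ is Hermitian and $\langle Lc,c'\rangle=\re\langle[c,\theta],[c',\theta]\rangle$. Thus $L$ is the symmetric operator of the quadratic form $c\mapsto|[c,\theta]|^2$. We have the following algebraic identity.

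\begin{lemma}\label{alg}
For every Hermitian $c\in\fk_x$,
\[
\re\big\langle[c,[H,\theta]],[c,\theta]\big\rangle=|Lc|^2+\frac14|[c,H]|^2+\frac12\sum_{i,j}\big|[c,[\theta_i,\theta_j^*]]\big|^2.
\]
\end{lemma}

\begin{proof}
The operator $\ad c$ is self-adjoint. Decompose $\theta_i=\sum_\alpha\theta_i^\alpha$ with $[c,\theta_i^\alpha]=\alpha\theta_i^\alpha$, $\alpha\in\mathbb R$. Then $[\theta_i^\alpha,(\theta_j^\beta)^*]$ lies in the eigenspace of eigenvalue $\alpha-\beta$. Put
\[
r=r(\alpha,\beta,\gamma,\epsilon)=\sum_{i,j}B\big([\theta_i^\alpha,(\theta_i^\beta)^*],[\theta_j^\gamma,(\theta_j^\epsilon)^*]\big).
\]
By invariance of $B$ we have $r=0$ unless $\alpha+\gamma=\beta+\epsilon$. Also $r$ is unchanged when $(\alpha,\beta)$ and $(\gamma,\epsilon)$ are exchanged, and $\bar r=r(\beta,\alpha,\epsilon,\gamma)$. By \eqref{trip} and invariance of $B$,
\begin{equation}\label{swap}
r=\sum_{i,j}B\big([\theta_i^\alpha,(\theta_j^\epsilon)^*],[\theta_j^\gamma,(\theta_i^\beta)^*]\big).
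\end{equation}
In what follows, sums containing $r$ run over all $(\alpha,\beta,\gamma,\epsilon)$. We have
\[
\big\langle[c,[H,\theta]],[c,\theta]\big\rangle=\sum_jB\big(H,[\theta_j,((\ad c)^2\theta_j)^*]\big)=\sum\epsilon^2r.
\]
By the symmetries of $r$ its real part is $\frac14\sum(\alpha^2+\beta^2+\gamma^2+\epsilon^2)r$. Next, $Lc=\frac12\sum_{i,\alpha,\beta}(\alpha+\beta)[\theta_i^\alpha,(\theta_i^\beta)^*]$ is Hermitian, so that
\[
|Lc|^2=B(Lc,Lc)=\frac14\sum(\alpha+\beta)(\gamma+\epsilon)r.
\]
Since $[c,H]^*=-[c,H]$ and $[c,[\theta_i,\theta_j^*]]^*=-[c,[\theta_j,\theta_i^*]]$, we obtain, using \eqref{swap} for the second line,
\begin{align*}
|[c,H]|^2&=-\sum(\alpha-\beta)(\gamma-\epsilon)r=\sum(\alpha-\beta)^2r,\\
\sum_{i,j}\big|[c,[\theta_i,\theta_j^*]]\big|^2&=-\sum(\alpha-\epsilon)(\gamma-\beta)r=\sum(\alpha-\epsilon)^2r.
\end{align*}
The lemma follows, since for $\alpha+\gamma=\beta+\epsilon$ one has
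\[
\alpha^2+\beta^2+\gamma^2+\epsilon^2=(\alpha+\beta)(\gamma+\epsilon)+(\alpha-\beta)^2+2(\alpha-\epsilon)^2.\qedhere
\]
\end{proof}

We now apply the maximum principle, as in the Schwarz lemma of Yau~\cite{Ya2} and its versions for a largest eigenvalue (cf.\ Ni~\cite{Ni}).

\begin{prop}\label{schwarz}
For every $x\in S$ and every Hermitian $c\in\fk_x$ we have $|[c,\theta]|\le|c|$.
\end{prop}

\begin{proof}
Let $\lambda$ be the maximum of $|[c,\theta]|^2$ over the compact set of all Hermitian unit vectors of the bundle $\fk$, and suppose it is attained at $c\in\fk_x$. Then $Lc=\lambda c$. Extend $c$ near $x$ by parallel transport along the geodesics issuing from $x$. The extension is Hermitian and of unit length, and $\nabla c=0$, $\square c=0$ at $x$. The function $|[c,\theta]|^2$ has a maximum at $x$. By \eqref{lap} and Lemma~\ref{alg} we have at that point
\begin{align*}
0\ge\square|[c,\theta]|^2&\ge2\re\big\langle[c,\square\theta],[c,\theta]\big\rangle\\
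&=\re\big\langle[c,[H,\theta]],[c,\theta]\big\rangle-\lambda\ \ge\ \lambda^2-\lambda.
\end{align*}
Hence $\lambda\le1$.
\end{proof}

\noindent\textbf{Remark.}
The constant is sharp, since equality holds for $S=X$, $f=\mathrm{id}$ and $c=Z$. Its exact value is essential in the next section.

\section{Parallelism of holomorphic bundle maps into the tangent bundle of a K\"ahler-Einstein manifold}

Using $B$ we regard a holomorphic bundle map $\pi:\fp^+\to T(S)$ as a holomorphic section $\pi=\sum_ie_i\otimes\pi_i$ of $T(S)\otimes\fp^-$. The adjoint of $\theta$ is the smooth section $\theta^*=\sum_ie_i\otimes\theta_i^*$ of the same bundle, and $\nabla_i\theta^*=0$ because $\theta$ is holomorphic. We consider the contractions
\[
z=\sum_i[\theta_i,\pi_i],\qquad\dv\pi=\sum_i\nabla_i\pi_i.
\]
The first is a holomorphic section of $\fk$, and the second is a smooth section of $\fp^-$. Write $[\theta^*,z]=\sum_ie_i\otimes[\theta_i^*,z]$. By \eqref{adj},
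\begin{equation}\label{pair}
\langle[\theta^*,z],\pi\rangle=|z|^2.
\end{equation}
The following two lemmas estimate $z$ in opposite directions.

\begin{lemma}\label{lower}
$\|\pi\|^2+\|\dv\pi\|^2=\|z\|^2$.
\end{lemma}

\begin{proof}
Since $\pi$ is holomorphic, \eqref{curv} gives
\[
\nabla_{\bar j}\dv\pi=\sum_i[[\theta_i,\theta_j^*],\pi_i]-\sum_{i,k}\langle R^S(e_i,\bar e_j)e_k,e_i\rangle\,\pi_k.
\]
As $[\theta_j^*,\pi_i]=0$, the first sum is $[z,\theta_j^*]$. By the Einstein condition the second sum is $-\pi_j$. Thus $\nabla_{\bar j}\dv\pi=\pi_j-[\theta_j^*,z]$. Take the inner product with $\pi_j$, sum over $j$ and integrate by parts. By \eqref{pair} we get $-\|\dv\pi\|^2=\|\pi\|^2-\|z\|^2$.
\end{proof}

\begin{lemma}\label{upper}
$\|[\theta^*,z]\|^2+\frac12\|\nabla z\|^2\le\|z\|^2$.
\end{lemma}

\begin{proof}
Since $z$ is holomorphic, integration by parts together with \eqref{curv} and \eqref{adj} gives
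\[
\|\nabla z\|^2=-([H,z],z)=\|[\theta,z]\|^2-\|[\theta^*,z]\|^2.
\]
Write $z=a+\sqrt{-1}\,b$ with $a,b$ Hermitian, so that $|z|^2=|a|^2+|b|^2$. We have $|[\theta^*,z]|=|[\theta,z^*]|$. By the parallelogram law and Proposition~\ref{schwarz},
\[
|[\theta,z]|^2+|[\theta^*,z]|^2=2|[\theta,a]|^2+2|[\theta,b]|^2\le2|z|^2.
\]
Integrating and subtracting the first formula we obtain the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{par}]
By \eqref{pair} and Lemmas~\ref{lower} and~\ref{upper},
\[
\|[\theta^*,z]-\pi\|^2=\|[\theta^*,z]\|^2-2\|z\|^2+\|\pi\|^2\le-\tfrac12\|\nabla z\|^2-\|\dv\pi\|^2.
\]
It follows that
\begin{equation}\label{key}
\nabla z=0\qquad\text{and}\qquad\pi=[\theta^*,z].
\end{equation}
Since $\nabla_i\theta^*=0$, we conclude that $\nabla_i\pi=0$. Also $\nabla_{\bar i}\pi=0$ because $\pi$ is holomorphic. Hence $\pi$ is parallel.
\end{proof}

\section{Compact splitting submanifolds as graphs in totally geodesic products}

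Let $\mathcal P$ be the finite-dimensional space of parallel sections of $T^*(S)\otimes\fp^+$ over $S$. Let $\psi\in\mathcal P$ be the $L^2$-orthogonal projection of $\theta$, and write
\[
\theta=\psi+\chi,\qquad\chi\perp\mathcal P.
\]
We show that this decomposition of $df$ comes from a decomposition of $F$.

\begin{lemma}\label{orth}
At every point of $S$ we have $[\psi_i^*,\chi_j]=0$ for all $i,j$.
\end{lemma}

\begin{proof}
The adjoint $\psi^*$ is parallel and hence holomorphic, so that \S4 applies to $\pi=\psi^*$. By \eqref{key}, $z=\sum_i[\theta_i,\psi_i^*]$ is parallel and $\psi=[z^*,\theta]$. The section $c=\sum_i[\psi_i,\psi_i^*]$ is parallel and Hermitian. Thus $y=z-c=\sum_i[\chi_i,\psi_i^*]$ is parallel, and $[\psi,y]\in\mathcal P$. By \eqref{adj},
\[
\|y\|^2=-(\chi,[\psi,y])=0.
\]
Therefore $z=c$ and $[c,\theta]=\psi$. Hence $[c,\chi]=\psi-[c,\psi]$ belongs to $\mathcal P$, and by \eqref{trip}
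\[
0=([c,\chi],\chi)=\int_S\sum_{i,j}|[\psi_i^*,\chi_j]|^2.\qedhere
\]
\end{proof}

\begin{prop}\label{prod}
There is a totally geodesic product $\Omega_1\times\Omega_2\subset\Omega$ containing $F(\widetilde S)$, on which $\tau(\pi_1(S))$ acts through $\Aut(\Omega_1)\times\Aut(\Omega_2)$, such that the components of $F=(F_1,F_2)$ satisfy $dF_1=\psi$ and $dF_2=\chi$. Moreover $F_1$ is a submersion.
\end{prop}

Here $\Omega_1$ is a point if $\psi=0$.

\begin{proof}
Let $E_1\subset\fp^+$ be the image of $\psi$, and put $E_2=\{w\in\fp^+:[E_1^*,w]=0\}$. Both are parallel subbundles, and $\chi$ takes values in $E_2$ by Lemma~\ref{orth}. They are orthogonal, because $\langle w,v\rangle=B(Z,[w,v^*])$ for $v,w\in\fp^+$. Since $\psi$ is parallel it intertwines the curvature operators, and by \eqref{curv} and Lemma~\ref{orth}
\[
\psi\big(R^S(\xi,\bar\eta)\zeta\big)=-[[\theta\xi,(\theta\eta)^*],\psi\zeta]=-[[\psi\xi,(\psi\eta)^*],\psi\zeta].
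\]
Hence $[[E_1,E_1^*],E_1]\subset E_1$, and $\fg_1:=E_1^*\oplus[E_1,E_1^*]\oplus E_1$ is a bundle of $*$-invariant subalgebras. Now $E_2$ is the intersection of $\fp^+$ with the centralizer of $\fg_1$. It follows that $\fg_2:=E_2^*\oplus[E_2,E_2^*]\oplus E_2$ is also a bundle of subalgebras, and that $[\fg_1,\fg_2]=0$.

Each $\fg_k$ is preserved by $\nabla$. It is also preserved by $\ad(\theta\xi)$ and $\ad(\theta\xi)^*$, since $\theta\xi\in E_1\oplus E_2$. By \eqref{flat}, $\fg_k$ lifts to a constant subbundle of $\widetilde S\times\fg$. In other words it is given by a fixed subalgebra of $\fg$, still denoted $\fg_k$, which is normalized by $\tau(\pi_1(S))$. Fix $x_0\in\widetilde S$ and put $o=F(x_0)$. By its form, $\fg_k$ is the complexification of a subalgebra of $\fg_{\mathbb R}$ invariant under the Cartan involution at $o$. Let $G_k$ be the corresponding connected group. The subspaces $E_1,E_2\subset T_o(\Omega)$ define orthogonal commuting Lie triple systems. Hence the orbit $P=G_1G_2\cdot o$ is a totally geodesic product of $\Omega_1=G_1\cdot o$ and $\Omega_2=G_2\cdot o$ (see \cite[Chapter IV, \S7]{He}). The two foliations of this product are given by the orbits of $G_1$ and $G_2$.

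Let $x(t)$ be a smooth path in $\widetilde S$ starting at $x_0$, and $\xi(t)$ be the $(1,0)$-part of its velocity. Then $F(x(t))$ is an integral curve of the time-dependent Killing field $\theta\xi(t)+(\theta\xi(t))^*\in\fg_1+\fg_2$. This field is tangent to the closed submanifold $P$, so that $F(\widetilde S)\subset P$. For $\gamma\in\pi_1(S)$, the automorphism $\tau(\gamma)$ normalizes $G_1$ and $G_2$ and maps $o$ to $F(\gamma x_0)\in P$. It therefore preserves $P$ and both foliations. Finally, the holomorphic tangent space of the $G_k$-orbit at $F(x)$ is the fiber of $E_k$ at $x$. Thus $dF_1=\psi$, $dF_2=\chi$, and $dF_1$ is surjective.
\end{proof}

For the factors of higher rank we use the following form of Mok's Hermitian metric rigidity (\cite{Mo87}, cf.\ also~\cite{MSY}). We include the short proof.

\begin{lemma}\label{null}
Suppose that $R^S$ is parallel. If $\alpha,\zeta\in T_x(S)$ satisfy $R^S(\alpha,\bar\alpha)\zeta=0$, then $(\nabla_\alpha\theta)\zeta=0$.
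\end{lemma}

\begin{proof}
Put $q(\xi,\bar\eta)=\langle\theta\xi,\theta\eta\rangle$. For any such pair $(\alpha,\zeta)$, \eqref{curv} and \eqref{trip} give
\[
(\nabla_{\bar\alpha}\nabla_\alpha q)(\zeta,\bar\zeta)=|(\nabla_\alpha\theta)\zeta|^2+|[(\theta\alpha)^*,\theta\zeta]|^2.
\]
The condition on $(\alpha,\zeta)$ is invariant under parallel transport. Average the identity over the orbit of the given pair under the closure of the holonomy group, and over the parallel translates of this orbit at the other points of $S$. The left side becomes the contraction of $\nabla\nabla q$ with a parallel tensor. This is a divergence, so its integral over $S$ is zero. The right side is continuous and nonnegative, and hence vanishes on the whole orbit.
\end{proof}

We can now complete the classification.

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (b), and write $F=(F_1,F_2)$. Along $\Omega_1\times\Omega_2$ the tangent bundle of the first factor is a parallel subbundle of $T(\Omega)$, so the orthogonal projection onto it is holomorphic. Composing with $(dF_1)^{-1}$ we get a $\pi_1(S)$-equivariant holomorphic left inverse of $dF$. This proves (a).

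Assume (a), give $S$ its K\"ahler-Einstein metric, and let $\pi$ be any splitting. By Theorem~\ref{par}, $\pi$ is parallel, and hence so is the complement $\ker\pi$. We claim that $\psi$ is injective. Let $\kappa$ be the orthogonal projection of $T(S)$ onto the parallel subbundle $\ker\psi$. Then
\[
\operatorname{rank}(\kappa)=\tr(\kappa\pi\theta\kappa)=\tr(\kappa\pi\chi\kappa)=\langle\chi,(\kappa\pi)^*\rangle.
\]
As $(\kappa\pi)^*\in\mathcal P$, the integral of the last expression is zero. So $\kappa=0$, as claimed.

By Proposition~\ref{prod}, $F_1:\widetilde S\to\Omega_1$ is now a local biholomorphism. The metric which it induces on $\widetilde S$ descends to the compact manifold $S$ and is therefore complete. Thus $F_1$ is a covering map, hence a biholomorphism, and (b) holds with $\varphi=F_2\circ F_1^{-1}$. Since $dF_1=\psi$ is parallel, $F_1$ identifies the Levi-Civita connections of $h$ and of $\Omega_1$. In particular $R^S$ is parallel.

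We prove (1). The graph of $\varphi$ is totally geodesic if and only if $\varphi$ sends parametrized geodesics to parametrized geodesics, i.e., if and only if $d\varphi$ is parallel. This means that $\chi\in\mathcal P$, which is equivalent to $\chi=0$.

For (2), let $T(\widetilde S)=\bigoplus_jT_j$ be the decomposition given by the irreducible factors of $\Omega_1$. By Lemma~\ref{null} the symmetric bilinear form $\nabla\theta$ vanishes on $T_j\times T_k$ for $j\ne k$. Suppose the $j$-th factor has rank $\ge2$, and let $K_j$ be its connected isotropy group at a given point. The products $\alpha\odot\zeta$ with $\alpha,\zeta\in T_j$ and $R^S(\alpha,\bar\alpha)\zeta=0$ span a $K_j$-invariant subspace $U\subset S^2T_j$. It is known that $S^2T_j$ is the sum of two inequivalent irreducible representations~\cite{Sc}. These are the eigenspaces of the Hermitian form on $S^2T_j$ defined by the curvature, and both eigenvalues are nonzero (\cite{CV}, \cite{Bo1}). If $\alpha,\zeta\ne0$ are tangent to the two factors of a totally geodesic bidisk, then $\alpha\odot\zeta\in U$ is nonzero and isotropic for this form, so it lies in neither summand. Hence $U=S^2T_j$, and by Lemma~\ref{null} $\nabla\theta$ vanishes on $T_j\times T_j$ as well.

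Let $\nu$ be the projection onto the sum of the $T_j$ of rank $\ge2$. It descends to a parallel endomorphism of $T(S)$, and we have just shown that $\theta\nu$ is parallel. Therefore $\chi\nu=\theta\nu-\psi\nu\in\mathcal P$, and $\|\chi\nu\|^2=(\chi,\chi\nu)=0$. This proves (2).
\end{proof}

\noindent\textbf{Remark.}
Let $\Omega$ be irreducible and $f$ be splitting. If $\chi\xi\ne0$, then $\theta\xi$ has nonzero components along both factors of $\Omega_1\times\Omega_2$, so it does not minimize the holomorphic sectional curvature and is not characteristic. Thus $f$ is totally geodesic as soon as its tangent vectors are characteristic over a nonempty open subset of $S$. This recovers the total geodesy in \cite[Theorem 2.1]{MN}, and in particular the theorem of~\cite{Mo05} for ball quotients.

\section{Dimension bounds for quotients of irreducible bounded symmetric domains}

We start with the existence statement which complements Theorem~\ref{main}. Examples of this kind in quotients of $D^I_{2,p}$ were pointed out in \cite[\S5]{MN}.

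\begin{prop}\label{real}
Let $\Omega_1\times\Omega_2\subset\Omega$ be a totally geodesic product, $\Lambda\subset\Aut(\Omega_1)$ be a cocompact lattice, and $\varphi:\Omega_1\to\Omega_2$ be a holomorphic map equivariant under a homomorphism $\Lambda\to\Aut(\Omega_2)$. Then for some torsion-free discrete $\Gamma\subset\Aut(\Omega)$ the graph of $\varphi$ descends to a compact splitting submanifold of $\Omega/\Gamma$. It is totally geodesic if and only if $d\varphi$ is parallel.
\end{prop}

\begin{proof}
After passing to a subgroup of finite index, $\Lambda$ embeds as a discrete subgroup of $\Aut_0(\Omega_1)\times\Aut_0(\Omega_2)$ preserving the graph. The connected semisimple subgroup of $\Aut_0(\Omega)$ generated by the transvections along $\Omega_1\times\Omega_2$ maps onto this product of groups with finite kernel. The preimage of $\Lambda$ is a finitely generated discrete linear group. By Selberg's lemma it has a torsion-free subgroup $\Gamma$ of finite index. The graph is closed and $\Gamma$-invariant, with compact quotient, and the quotient is splitting by Theorem~\ref{main}. The last assertion was noted in the proof of that theorem.
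\end{proof}

Let now $\Omega$ be irreducible of rank $\ge2$. For $v\in\fp^+=T_o(\Omega)$ put $N_v=\{w\in\fp^+:[v^*,w]=0\}$. This is the space of vectors having zero bisectional curvature with $v$. We need two standard facts, both recalled in \cite[\S4]{MN}.
\begin{enumerate}
\item[(i)] If $\alpha$ is a characteristic vector, i.e., a nonzero vector tangent to a factor of a maximal polydisk, then $N_\alpha=T_o(\Omega')$ for a totally geodesic product $\Delta\times\Omega'\subset\Omega$, where $\Omega'$ is as in the table of \S2.2 (see~\cite{Wo}).
\item[(ii)] If $V,W\subset\fp^+$ are nonzero subspaces with $[V^*,W]=0$, then $\dim V+\dim W\le\rho(\Omega):=1+\dim\Omega'$ (Siu~\cite{Si}, Zhong~\cite{Zh}).
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{dim}]
(1) Suppose $S$ is not totally geodesic. By Theorem~\ref{main}, $\dim\Omega_2>0$ and $\Omega_1$ has a factor of rank 1. Choose a nonzero $v\in T_o(\Omega_2)$, so that $T_o(\Omega_1)\subset N_v$. By the Polydisk Theorem~\cite{Wo}, $v=\sum_j\alpha_j$ with characteristic vectors $\alpha_j$ satisfying $[\alpha_j,\alpha_k^*]=0$ for $j\ne k$. By \eqref{trip}, $|[v^*,w]|^2=\sum_j|[\alpha_j^*,w]|^2$ for all $w\in\fp^+$. Hence $N_v\subset N_{\alpha_1}$, and by (i) $\Omega_1$ is a totally geodesic submanifold of $\Omega'$. If $\Omega$ has rank 2, then $\dim\Omega'=\delta(\Omega)$ and we are done.

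Suppose $\Omega$ has rank $\ge3$, so that $\Omega'$ is irreducible of rank $\ge2$. If $\Omega_1$ is reducible, then (ii) applied to $\Omega'$ gives $\dim(S)\le\rho(\Omega')$. This number is $2$ for $\Omega=D^{II}_6$ and $\Omega=D^{VI}$, and it equals $\delta(\Omega)$ in the other cases. If $\Omega_1$ is irreducible, it is the ball $\BB^s$. Then $\mathfrak{sl}(s+1,\mathbb C)$ is a proper subalgebra of the complexified Lie algebra $\fg'$ of $\Aut(\Omega')$, and we argue as follows.

For $\Omega=D^I_{m,n}$ we have $\fg'=\mathfrak{sl}(m+n-2,\mathbb C)$, so that
\[
s\le m+n-4=\delta(\Omega)-(m-3)(n-3)\le\delta(\Omega).
\]
For $\Omega=D^{III}_n$ the algebra $\fg'$ has rank $n-1$, so that
\[
s\le n-1=\delta(\Omega)-\tfrac12(n-2)(n-3)\le\delta(\Omega).
\]
In the remaining cases $\fg'=\mathfrak{so}(2l,\mathbb C)$, with $l=n-2\ge4$ for $D^{II}_n$ and $l=6$ for $D^{VI}$. Comparing ranks, $s\le l$. For $l\ge4$ the only nontrivial irreducible representations of $\mathfrak{sl}(l+1,\mathbb C)$ of dimension $\le2l$ are the standard one and its dual. So this algebra has no nontrivial self-dual representation of dimension $2l$, and $s\le l-1$. This gives $s\le n-3\le\delta(D^{II}_n)$ for $n\ge6$, and $s\le5$ for $D^{VI}$.

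\vskip 0.2cm
(2) Let $\varphi_0:\Delta\to\Delta$ be a lift of a ramified covering between compact Riemann surfaces of genus $\ge2$. Its differential has zeros but does not vanish identically, so it is not parallel. Consider a totally geodesic $\Delta\times\Omega''\times\Delta\subset\Omega$, where
\[
\Omega''=D^I_{m-2,n-2},\quad D^{II}_{n-4},\quad D^{III}_{n-2}
\]
for $\Omega=D^I_{m,n}$ ($m\ge3$), $D^{II}_n$ ($n\ge7$), $D^{III}_n$ ($n\ge3$) respectively, and $\Omega''$ is a point for $D^{IV}_n$ and $D^I_{2,2}$. Such a product exists by (i). By Borel~\cite{Bo2}, $\Aut(\Omega'')$ contains a cocompact lattice. Apply Proposition~\ref{real} with $\Omega_1=\Delta\times\Omega''$, $\Omega_2=\Delta$, the product lattice, and $\varphi(u,w)=\varphi_0(u)$. We obtain an example of dimension $1+\dim\Omega''=\delta(\Omega)$.

There remain $D^I_{2,3}$, $D^I_{2,4}$, $D^{II}_5$ and $D^{II}_6$. In each case $\Omega'$ contains a totally geodesic $\BB^k$ with $k=\delta(\Omega)\in\{2,3\}$ (recall that $D^{II}_3\cong\BB^3$). For $k=2,3$ there is a compact quotient of $\BB^k$ with a surjective holomorphic map onto a compact Riemann surface of genus $\ge2$. The case $k=2$ is due to Livn\'e and the case $k=3$ to Deraux, see~\cite{De} for both. The lift $\varphi:\BB^k\to\Delta$ cannot have parallel differential, since $\ker d\varphi$ would be a proper nonzero parallel subbundle of $T(\BB^k)$. Proposition~\ref{real}, applied to $\BB^k\times\Delta\subset\Omega$, gives the desired examples.

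\vskip 0.2cm
(3) If such a map exists, the argument just given applies with $k=p-1$. Conversely, let $S\subset D^I_{2,p}/\Gamma$ be a compact splitting submanifold of dimension $p-1$ which is not totally geodesic. By the proof of (1), $\Omega_1=\Omega'=\BB^{p-1}$. By (ii), $\dim\Omega_2=1$. The group $\pi_1(S)$ acts on $\Omega_1$ as a cocompact lattice, and $\varphi:\BB^{p-1}\to\Delta$ is nonconstant and equivariant.
\end{proof}

\noindent\textbf{Remark.}
We have not determined the optimal bound for $D^I_{2,p}$ with $p\ge5$, nor for $D^V$ and $D^{VI}$. Each of these domains contains a totally geodesic $\BB^3\times\Delta$. Hence the largest dimension of a compact splitting submanifold which is not totally geodesic lies between $3$ and $\delta(\Omega)$. The upper value would be attained if some compact ball quotient of dimension $\delta(\Omega)$ mapped holomorphically onto a compact Riemann surface of genus $\ge2$. To our knowledge no such ball quotient is known in dimension $\ge4$. The classification in Theorem~\ref{main} does not depend on this question.

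\end{document}
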